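\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem*{theon}{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\rd}{\mathrm{d}}
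\newcommand{\ddc}{\mathrm{dd}^c}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{\textbf{A non-archimedean Zdunik theorem for polarized endomorphisms in arbitrary dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the polarized endomorphisms over a non-archimedean field whose canonical measure has maximal tropical dimension. Their Julia sets are compact flat orbifolds, on which they act as Latt\`es maps of totally degenerate abelian varieties do. There is no restriction on the dimension or on the characteristic.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

A basic rigidity theorem of complex dynamics says that Latt\`es maps can be recognized from their equilibrium measure. For an endomorphism of $\PP^n(\C)$ of degree at least $2$, three conditions are equivalent: this measure has Hausdorff dimension $2n$; it is absolutely continuous; the map is a finite quotient of an affine endomorphism of an abelian variety. Zdunik \cite{Zd} proved this for $n=1$. Berteloot and Dupont \cite{BD} proved it for all $n$, using earlier work of Berteloot and Loeb \cite{BLo}.

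The problem also makes sense over an algebraically closed, complete, non-trivially valued non-archimedean field $K$. Let $X$ be a normal projective variety over $K$ of dimension $n\geq1$. Let $f:X\to X$ be {\em polarized}, that is, $f^*L\cong L^d$ for an ample line bundle $L$ and an integer $d\geq2$. Then $L$ has a canonical metric $\|\;\|$ \cite{Zh}, which defines an invariant probability measure
\[
\mu=c_1(L,\|\;\|)^{\wedge n}/\deg_L(X)
\]
on the Berkovich space $X^{\an}$ \cite{Ch}. We call its support $J$ the {\em Julia set}.

The size of $\mu$ can be read from its tropicalizations. For an $n$-tuple $t=(t_1,\dots,t_n)$ of nonzero rational functions, let $X_t\subset X$ be the locus where all $t_i$ are invertible, and let $\nu_t$ be the image of $\mu|_{X_t^{\an}}$ under
\[
\Log t=(\log|t_1|,\dots,\log|t_n|):X_t^{\an}\longrightarrow\R^n .
\]
Let $\dim\nu_t$ be the least Hausdorff dimension of a Borel set of full $\nu_t$-measure. We call $\dim\mu=\sup_t\dim\nu_t\leq n$ the {\em tropical dimension} of $\mu$. The complex theorem then has two counterparts.
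\begin{description}
\item[(A)] For which $f$ does some $\nu_t$ have a nonzero absolutely continuous part?
\item[(D)] For which $f$ is $\dim\mu=n$?
\end{description}

For $X=\PP^1$ the answer comes from the work of Favre and Rivera-Letelier \cite[Th\'eor\`eme A]{FR}. They show that if $\mu$ has no atom and charges a segment, then $J$ lies in a segment and $f$ is of affine Bernoulli type. If in addition $\mu$ is not singular with respect to length, then $J$ is a segment, which $f$ folds with constant slope $\sqrt d$. They point out that the latter property survives small perturbations of $f$, so only the dynamics on $J$ can be rigid. Their proof uses the tree structure of the Berkovich line. A different rigidity question in one variable, that of polynomials with the same Julia set, is treated in \cite{GY}. We know of no earlier answer to (A) or (D) for $n\geq2$.

We answer both questions in general. By a {\em totally degenerate Latt\`es map} we mean a polarized endomorphism of $\cA/G$ induced by an affine endomorphism of $\cA$, where $\cA$ is a totally degenerate abelian variety and $G$ is a finite group of automorphisms of the variety $\cA$.

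\begin{theon}[Theorem \ref{main}]
The following conditions are equivalent.
\begin{itemize}
\item[(a)] $\dim\mu=n$.
\item[(b)] Some $\nu_t$ is not singular with respect to Lebesgue measure.
\item[(c)] $f$ has a flat uniformization (Definition \ref{flat}). In particular, $J\cong\R^n/\Gamma$ for a crystallographic group $\Gamma$, the measure $\mu$ is the normalized Euclidean volume, and $f|_J$ is induced by a similarity of ratio $\sqrt d$.
\end{itemize}
When they hold, $(J,f,\mu)$ is topologically conjugate to the corresponding triple of a totally degenerate Latt\`es map.
\end{theon}

The proof passes through real convex analysis. On the skeleton of a torus, the non-archimedean Monge--Amp\`ere operator becomes the real one \cite{Gu,Liu,CD,Vi}. We apply Alexandrov's differentiability theorem to the Legendre transform of the canonical potential. Along a typical backward orbit, the dynamics magnifies the resulting second order expansion into an exact identity, so the potential is a quadratic polynomial on a piece of skeleton (Theorem \ref{quad}). We then build a Poincar\'e map $\R^n\to J$ and show that it is an orbifold covering. Inverse branches along typical orbits are used as in \cite{BrD,BD}, and the Poincar\'e map as in \cite{BLo}. Analytic continuation is not available for our piecewise affine maps, and a reflection argument takes its place (Lemma \ref{sim}).

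A word on notation: $\Xi=\log|K^\times|$ is the value group, and $|\;|$ also denotes the usual norms of real vectors and matrices. An affine map is {\em rational} if its linear part has entries in $\Q$ and its constant term has entries in $\Xi$. Piecewise affine functions are real-valued and continuous, with locally finitely many pieces. The letters $c$ and $C$ denote positive constants which may vary. We freely replace $L$ by a power, which does not change $\mu$; in particular $L$ is very ample. {\em In Sections \ref{s2}--\ref{s5} we assume that $K$ has a countable dense subfield.} Then $\Xi$ is countable and $X^{\an}$ is metrizable. This assumption is removed in Section \ref{s6}.

\section{The canonical measure}\label{s2}

This section contains the general properties of $\mu$ that we need. They parallel the complex case (cf.\ \cite{DS}). We give proofs in order to cover singular varieties and inseparable maps. For Berkovich spaces we refer to \cite{Be}.

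\medskip
{\em Invariance.} The map $f$ is finite of degree $d^n$. Let $q:\widetilde X\to X$ be the normalization of $X$ in a normal closure of $K(X)/f^*K(X)$. Put $\pi=f\circ q$, and let $G$ be the automorphism group of the covering $\pi$. Since $X$ is normal, $\pi$ identifies the topological space $X^{\an}$ with $\widetilde X^{\an}/G$. The metrized line bundles $q^*L$ and $\pi^*L=q^*L^d$ define the same probability measure $\widetilde\mu$. It is $G$-invariant, and $q_*\widetilde\mu=\pi_*\widetilde\mu=\mu$ by the projection formula.

\begin{lem}\label{open}
We have $f^{-1}(J)=J$, the map $f:J\to J$ is open, and $f$ sends $\mu$-null sets to $\mu$-null sets.
\end{lem}

\begin{proof}
The support of $\widetilde\mu$ is $G$-invariant, so it equals $\pi^{-1}(J)$. Applying $q$ gives $J=f^{-1}(J)$. For any $Z\subset X^{\an}$ we have $\pi^{-1}(f(Z))=G\cdot q^{-1}(Z)$. This set is open if $Z$ is open, and null if $Z$ is null.
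\end{proof}

{\em Mixing.} For a continuous function $\chi$ on $X^{\an}$, define $\cL\chi$ by requiring $(\cL\chi)\circ\pi$ to be the $G$-average of $\chi\circ q$. Then $\int\chi\cdot(\chi'\circ f)\,\rd\mu=\int\cL\chi\cdot\chi'\,\rd\mu$ for every bounded Borel function $\chi'$.

\begin{prop}\label{mix}
The measure $\mu$ is mixing for $f$.
\end{prop}

\begin{proof}
Let $\cU$ be the set of functions $u=\frac1m\max_i\log\|s_i\|$, where the $s_i$ are finitely many nonzero sections of $L^m$ without common zero. The linear span of $\cU$ contains the model functions, so it is dense in $C^0(X^{\an})$. We claim that
\begin{equation}\label{two}
d\,\cL u\in\cU\qquad\text{and}\qquad\sup u-\int u\,\rd\mu\leq C\qquad\text{for all }u\in\cU .
\end{equation}
This gives $\int|\cL^ku-\int u\,\rd\mu|\,\rd\mu\leq2Cd^{-k}$, and the proposition follows.

For the first claim we may assume $m=dm'$, so that the $q^*s_i$ are sections of $\pi^*L^{m'}$. Consider the polynomial $\prod_{g\in G}g^*(\sum_iT_i\,q^*s_i)$ in variables $T_i$. Its coefficients are $G$-invariant sections of $\pi^*L^{m'|G|}$. By Gauss's lemma, the largest of the logarithms of their norms is $m|G|\,(\cL u)\circ\pi$. A fixed power of each coefficient descends to $X$, because $X$ is normal. Hence $d\,\cL u\in\cU$.

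For the second claim, choose sections $z_0,\dots,z_n$ of $L$ defining a finite map $X\to\PP^n$. Let $\|\;\|_0$ be the pull-back of the standard metric and $\mu_0$ its probability measure. Then $\mu_0$ is carried by the preimages $x_1,\dots,x_r$ of the Gauss point, and each $\|s\|_0$ attains its maximum at one of them. Integration by parts gives
\[
\Big|\int u\,\rd(\mu-\mu_0)\Big|\leq2n\sup\big|\log(\|\;\|/\|\;\|_0)\big| .
\]
So it suffices to show that, for a nonzero section $s$ of $L^m$, the values of $\log|s/z_0^m|$ at the points $x_a$ differ by at most $Cm$.

Over a complete algebraically closed extension of $K$, take the line through two points whose homogeneous coordinates have algebraically independent reductions over the residue field of $K$. This line is generic, so its preimage in $X$ is an irreducible curve by Bertini's theorem. Let $Y$ be its normalization. The Gauss point of the line lies over that of $\PP^n$, so each $x_a$ lifts to a point $y_a\in Y^{\an}$ of type II. The function $s/z_0^m$ has at most $m\deg_L(X)$ poles on $Y$. Hence the slopes of $\log|s/z_0^m|$ on $Y^{\an}$ are at most $m\deg_L(X)$ in absolute value. The points $y_a$ are at finite distance from each other, and \eqref{two} follows.
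\end{proof}

\section{Toric charts}\label{s3}

Here we introduce local coordinates in which the canonical metric gives a convex function, and we compare $\mu$ with the real Monge--Amp\`ere measure of that function.

\medskip
{\em Charts.} A {\em chart} consists of an $n$-tuple $t$ and an open set $U\subset X_t^{\an}$ which $t$ maps isomorphically onto $\Log^{-1}(B)\subset(\Gm^n)^{\an}$, where $B\subset\R^n$ is convex and open. We also fix a section $s_0$ of $L$ without zeros on $U$. Write $\tau=\Log t:U\to B$, and let $\iota:B\to U$ be the continuous section given by the monomial norms. For an analytic function $h=\sum_ac_at^a$ on $U$ we have
\begin{equation}\label{gauss}
\log|h(\iota u)|=\max_a\,(\log|c_a|+a\cdot u),\qquad|h|\leq|h|\circ\iota\circ\tau .
\end{equation}
The points of $\iota(B)$ lie over the generic point of $X$. The set $U$ is open and closed in $(\Log t)^{-1}(B)$, since it is the fixed locus of $(t|_U)^{-1}\circ t$.

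Call $u\in\R^n$ {\em generic} if its coordinates are linearly independent in the $\Q$-vector space $\R/\Xi$. The other points form a countable union of hyperplanes. If $u\in B$ is generic, distinct monomials have distinct absolute values on $\tau^{-1}(u)$, so $\tau^{-1}(u)=\{\iota u\}$. Since $\tau$ is proper, the preimages of small balls around $u$ form a basis of neighborhoods of $\iota u$. Note also that a rational affine self-map of $\R^n$ which takes a generic value is invertible.

We say that $x\in X^{\an}$ has {\em full rank} if $\Log t(x)$ is generic for some $t$. We write $\Xi_x=\log|\cH(x)^\times|$.

\begin{lem}\label{chart}
Every point $x$ of full rank has the form $\iota u$, with $u$ generic, in arbitrarily small charts.
\end{lem}

\begin{proof}
The group $\Xi_x/\Xi$ is torsion free and contains $\Z^n$ with finite index. Choose $t$ such that the $\log|t_i(x)|$ form a basis of it. For the valuation $x$, the fields $K(t)\subset K(X)$ then have the same value group and the same residue field, namely that of $K$. By the generalized stability theorem \cite{Ku}, the valued field $K(t)$ is defectless. Hence the map $t$, which is finite and flat over a neighborhood of $t(x)$, has local degree one at $x$. So it is a local isomorphism at $x$.
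\end{proof}

{\em Monge--Amp\`ere measures.} Fix a chart. Call a function on $U$ {\em psh} if it is a limit, uniformly on compact sets, of functions $\frac1m\max_i\log|h_i|$, where the $h_i$ are finitely many analytic functions without common zero. Put
\[
g=-\log\|s_0\|,\qquad\varphi=g\circ\iota .
\]
By the construction of the canonical metric, $g$ is psh. By \eqref{gauss}, the {\em potential} $\varphi$ is convex and $g\leq\varphi\circ\tau$.

We use the local Monge--Amp\`ere theory of \cite[\S\S5--6]{CD}; see also \cite[\S\S4--5]{Vi}. It attaches to a psh function $w$ a positive Radon measure $(\ddc w)^n$. This measure depends locally on $w$, and it is continuous under locally uniform convergence. We have $(\ddc g)^n=\deg_L(X)\,\mu|_U$. If $\psi$ is convex on $B$, then $\psi\circ\tau$ is psh and
\begin{equation}\label{real}
(\ddc(\psi\circ\tau))^n=n!\,\iota_*\MA(\psi),
\end{equation}
where $\MA(\psi)(Z)$ is the Lebesgue measure of the subgradient image $\partial\psi(Z)$. On totally degenerate abelian varieties, \eqref{real} is due to Gubler \cite{Gu} for piecewise affine and for canonical metrics, and to Liu \cite[Theorem 4.3]{Liu} for $C^3$ potentials. Put $c_0=n!/\deg_L(X)$.

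\begin{lem}\label{compare}
For every Borel set $Z\subset B$ we have $\mu(\iota Z)\leq c_0\MA(\varphi)(Z)$.
\end{lem}

\begin{proof}
For $\epsilon>0$, the psh function $w_\epsilon=\max(g,\varphi\circ\tau-\epsilon)$ equals $g$ near $\iota(B)$. So $(\ddc w_\epsilon)^n$ dominates the restriction of $(\ddc g)^n$ to $\iota(B)$. As $\epsilon\to0$, the function $w_\epsilon$ tends uniformly to $\varphi\circ\tau$. Now apply \eqref{real}.
\end{proof}

In general $\mu$ also has mass on $U\setminus\iota(B)$. The next lemma excludes this when $\varphi$ is differentiable. Its conclusion is a local form of the comparison property of \cite{Li}.

\begin{lem}\label{factor}
If $\varphi$ is differentiable on $B$, then $g=\varphi\circ\tau$. Consequently $\mu|_U=c_0\,\iota_*\MA(\varphi)$.
\end{lem}

\begin{proof}
By density, it suffices to prove $g(z)\geq\varphi(\tau z)$ for $z\in U(K)$. Rescaling $t$, we may assume $t(z)=(1,\dots,1)$. For $b>0$, let $z_b$ be the Gauss point of the polydisc $|t_i-1|\leq\exp(-b)$.

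Write $g$ as a limit of functions $g_m=\frac1m\max_i\log|h_{m,i}|$, and put $\varphi_m=g_m\circ\iota$. The convex functions $\varphi_m$ converge to $\varphi$, which is differentiable at $0$. Hence the diameter $\delta_m$ of $\partial\varphi_m(0)$ tends to $0$.

Choose $h=h_{m,i}$ with $\log|h(\iota0)|=m\varphi_m(0)$. Let $\widetilde h$ be the reduction of $h$ on $\tau^{-1}(0)$, after scaling $h$ to have norm one there. It is a nonzero Laurent polynomial whose exponents lie in $m\,\partial\varphi_m(0)$. So it vanishes at $(1,\dots,1)$ to order at most $nm\delta_m$. Expanding $h$ in powers of the $t_i-1$, we get
\[
g_m(z_b)\geq\varphi_m(0)-n\delta_mb .
\]
Thus $g(z_b)\geq\varphi(0)$ for every $b$. Finally $z_b\to z$ as $b\to\infty$.
\end{proof}

\section{A quadratic formula for the potential}\label{s4}

We now prove the local form of the rigidity theorem. Throughout this section we assume $\dim\mu=n$.

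\medskip
{\em The ramification exponent.} The points of full rank form a totally invariant set. On it we have the ramification index $e(x)=[\Xi_x:\Xi_{f(x)}]\in\{1,\dots,d^n\}$. The set and the function are Borel, because both can be described using countably many rational functions. Since $\dim\mu>n-1$, some $\nu_t$ charges the generic points. By Proposition \ref{mix}, $\mu$-almost every point therefore has full rank. We put
\[
\kappa=2\int\log e\,\rd\mu-n\log d .
\]

{\em The formula.} The following theorem provides a repelling periodic point near which the potential is quadratic.

\begin{theo}\label{quad}
There exist a chart, a positive definite quadratic form $Q$ on $\R^n$, an integer $\ell\geq1$ and an integer matrix $A$ with $Q\circ A=d^\ell Q$, such that $B$ is a $Q$-ball centered at $0$, the function $\varphi-Q$ is affine, and
\[
f^\ell(\iota(A^{-1}u))=\iota u\qquad\text{for all }u\in B .
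\]
\end{theo}

\begin{proof}
We proceed in six steps.

\medskip
{\em Step 1.} We choose a good set of positive measure. Fix $\delta\in(n-1,n)$. If $\kappa>0$, we also require
\begin{equation}\label{delta}
(n-\delta)\log d<\kappa/2 .
\end{equation}
Choose $t'$ with $\dim\nu_{t'}>\delta$. The points where the upper $\delta$-density of $\nu_{t'}$ is infinite form a set of dimension at most $\delta$. Hence there is a compact set $Z$ of positive measure such that $\nu_{t'}(Z\cap B(v,r))\leq Cr^\delta$ for all balls $B(v,r)$. Hyperplanes meet $Z$ in null sets, so we may assume that $Z$ consists of generic points.

Take a point of $(\Log t')^{-1}(Z)$ in the support of the restriction of $\mu$ to this set, and a chart around it (Lemma \ref{chart}). We may assume that $B$ is a ball, that $\varphi$ is bounded, that $t_i=s_i/s_0$ for sections $s_i$ of $L$, and that the $t'_i$ are units on $U$. Then $\Log t'$ is a rational affine function of $\tau$, and this affine map is invertible. We obtain a compact set $E\subset B$ of generic points such that $\nu=\tau_*(\mu|_{\iota E})$ is nonzero and
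\begin{equation}\label{frost}
\nu(B(v,r))\leq Cr^\delta\qquad\text{for all }v,r .
\end{equation}

Extend $\varphi$ by $+\infty$ outside $B$, and denote Legendre transforms by a star. A convex function is differentiable outside a set of dimension at most $n-1$, so $\varphi$ is differentiable $\nu$-almost everywhere. By Alexandrov's theorem, $\varphi^*$ has a second order Taylor expansion at Lebesgue almost every point. By Lemma \ref{compare}, $\nabla\varphi(u)$ is such a point for $\nu$-almost every $u$. Put
\[
D_u(v)=\varphi(u+v)-\varphi(u)-\nabla\varphi(u)\cdot v .
\]
Using Egorov's theorem, we shrink $E$ and restrict $\nu$ so that, uniformly for $u\in E$,
\begin{equation}\label{taylor}
D_u^*(p)=H_u(p)+o(|p|^2)\qquad(p\to0),
\end{equation}
where the $H_u$ form a bounded family of quadratic forms. It follows that $D_u(v)\geq c\min(|v|,|v|^2)$. Therefore, for small $\eta>0$ and all $u\in E$,
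\begin{equation}\label{sect}
S_u(\eta):=\{u+v:D_u(v)<\eta\}\subset B(u,C\sqrt\eta).
\end{equation}

{\em Step 2.} We show that the returns to $E$ are affine on balls of controlled size. A {\em branch of order $k$} is an invertible rational affine map $\alpha$ with integral linear part $M$, together with a convex open set $V\subset B$, such that $\alpha(V)\subset B$ and
\begin{equation}\label{branch}
f^k\circ\iota=\iota\circ\alpha\ \text{ on }V,\qquad\varphi\circ\alpha-d^k\varphi\ \text{ is affine on }V .
\end{equation}
At $\iota v$, for generic $v\in V$, the ramification index of $f^k$ is $|\det M|$.

Suppose that $u\in E$ and $f^k(\iota u)\in\iota E$. For $0\leq i\leq n$, consider
\[
h_i(v)=\log\big|(f^k)^*s_i/s_0^{d^k}\big|(\iota v)=\log\|s_i(f^k\iota v)\|+d^k\varphi(v).
\]
These functions are convex and piecewise affine, with integral slopes. They satisfy $h_i\leq Cd^k$ on $B$ and $h_i(u)\geq-Cd^k$. Hence they are $Cd^k$-Lipschitz on a fixed ball $B'$ with $E\subset B'\Subset B$, and they have at most $Cd^{nk}$ affine pieces there. Their corners in $B'$ thus lie in a union $W_k$ of at most $C^k$ hyperplanes, none of which contains a generic point.

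On the ball $V$ with center $u$ and radius
\[
\rho_k(u)=\min\big(\dist(u,W_k),\,cd^{-k}\big),
\]
the map $\alpha=(h_i-h_0)_{1\leq i\leq n}=\Log t\circ f^k\circ\iota$ is affine, its linear part satisfies $|M|\leq Cd^k$, and $\alpha(V)\subset B$. It is invertible because $\alpha(u)$ is generic. The connected set $f^k(\iota V)$ meets $U$, so it lies in $U$. Hence $f^k\iota v=\iota\alpha v$ for generic $v\in V$, and by continuity for all $v\in V$. Finally $\varphi\circ\alpha=d^k\varphi-h_0$. So $(\alpha,V)$ is a branch.

Identify $E$ with $\iota E$. Let $T:E\to E$ be the first return map, $R$ the return time, and $\rho(u)=\rho_{R(u)}(u)$. By \eqref{frost},
\[
\nu\{\dist(\cdot,W_k)<\epsilon\}\leq C^k\epsilon^{\delta-n+1}.
\]
It follows that $\int_{R=k}|\log\rho|\,\rd\nu\leq Ck\,\nu\{R=k\}+C2^{-k}$. Since $\int R\,\rd\nu=1$ by Kac's formula, $\log\rho$ is integrable.

\medskip
{\em Step 3.} We construct inverse branches. The natural extension of $(E,T,\nu/\nu(E))$ is ergodic. It provides random backward orbits $(u_j)_{j\geq0}$, with $Tu_{j+1}=u_j$ and each $u_j$ distributed as $\nu/\nu(E)$. Put $k_j=R(u_1)+\dots+R(u_j)\geq j$. Let $\alpha_j$ be the composite of the affine maps of Step 2 leading from $u_j$ to $u_0$, and let $M_j$ be its linear part. Step 2, applied with $k=k_j$, gives $|M_j|\leq Cd^{k_j}$. Put $\Delta_j=(\det M_j)^2d^{-nk_j}$. Almost surely:
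\begin{itemize}
\item[(i)] $\inf_jd^{j/2}\rho(u_j)>0$;
\item[(ii)] $u_0$ is a limit point of the sequence $(u_j)$;
\item[(iii)] $k_j^{-1}\log\Delta_j\to\kappa$, and $\liminf_j\Delta_j<\infty$ if $\kappa\leq0$.
\end{itemize}
Here (i) follows from the Borel--Cantelli lemma and (ii) from Poincar\'e recurrence. For (iii), note that $\log\Delta_j$ is a Birkhoff sum of the integrable function $\sum_{0\leq i<R}(2\log e\circ f^i-n\log d)$, whose $\nu$-integral is $\kappa$. The ergodic theorem gives everything except the last claim for $\kappa=0$. That case is Atkinson's theorem \cite{At}: in an ergodic system, the Birkhoff sums of an integrable function of mean zero almost surely accumulate at zero.

Fix such an orbit. By (i) and \eqref{sect}, for small $\eta>0$ we have
\[
V_j:=S_{u_j}(\eta d^{-k_j})\subset B(u_j,\rho(u_j)/2)\qquad\text{for all }j .
\]
For $j\geq1$, the branch of order $R(u_j)$ at $u_j$ satisfies $D_{u_{j-1}}(Mv)=d^{R(u_j)}D_{u_j}(v)$ for $|v|<\rho(u_j)$. Since sublevel sets are convex, it maps $V_j$ onto $V_{j-1}$. Thus $(\alpha_j,V_j)$ is a branch of order $k_j$ with image $V_0$. As $V_0$ is a neighborhood of $u_0$, \eqref{sect} gives
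\begin{equation}\label{contr}
|M_j^{-1}|=O(d^{-k_j/2}).
\end{equation}

{\em Step 4.} We prove that $\kappa\leq0$. Suppose that $\kappa>0$. Then there are a ball $B_1$, an index $j_0$ and an event of probability $p_0>0$ on which $u_0\in B_1\subset V_0$ and $\Delta_j\geq\exp(\kappa k_j/2)$ for all $j\geq j_0$. Let $\cB_k$ be the set of branches of order $k$ with image $B_1$ such that
\[
|M|\leq Cd^k,\qquad(\det M)^2\geq d^{nk}\exp(\kappa k/2).
\]
Let $\Omega_k$ be the union of their domains. On the above event, $u_j\in\Omega_{k_j}$ for $j\geq j_0$. Hence
\begin{equation}\label{tail}
\sum_{k\geq j}\nu(\Omega_k)\geq p_0\,\nu(E)\qquad\text{for all }j\geq j_0 .
\end{equation}

Take a generic point $w\in B_1$. Two rational affine maps which agree at a generic point are equal. So distinct elements of $\cB_k$ give distinct preimages of $\iota w$ under $f^k$. The fundamental inequality of valuation theory yields $\sum_{\cB_k}|\det M|\leq d^{nk}$.

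The domain of an element of $\cB_k$ is an ellipsoid of volume at most $C/|\det M|$, and its axes have length at least $cd^{-k}$. The number of balls of radius $d^{-k}$ needed to cover it is therefore at most
\[
Cd^{nk}/|\det M|\leq C|\det M|\exp(-\kappa k/2).
\]
Summing over $\cB_k$ and using \eqref{frost}, we get $\nu(\Omega_k)\leq Cd^{(n-\delta)k}\exp(-\kappa k/2)$. By \eqref{delta} this is summable, which contradicts \eqref{tail}.

\medskip
{\em Step 5.} We prove that $\varphi$ is quadratic near $u_0$, for an orbit as in Step 3. By (iii), we have $|\det M_j|=O(d^{nk_j/2})$ along a subsequence. Together with \eqref{contr}, this shows that the matrices $N_j=d^{-k_j/2}M_j^{\mathsf T}$ are bounded along that subsequence.

The convex function $F_j(v)=d^{k_j}D_{u_j}(M_j^{-1}v)$ equals $D_{u_0}$ on $V_0-u_0$. For small $p$, the concave function $p\cdot v-D_{u_0}(v)$ attains its maximum in this open set. The same point then maximizes $p\cdot v-F_j(v)$. So, for $p$ in a neighborhood of $0$ independent of $j$, \eqref{taylor} gives
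\[
D_{u_0}^*(p)=F_j^*(p)=d^{k_j}D_{u_j}^*(d^{-k_j/2}N_jp)=H_{u_j}(N_jp)+o(1).
\]
Passing to a further subsequence, we find that $D_{u_0}^*$ coincides near $0$ with a quadratic form $H\geq0$.

A zero of $D_{u_0}^*$ is a subgradient of $D_{u_0}$ at $0$, and $D_{u_0}$ is differentiable there. Hence $H$ is positive definite. By duality, $D_{u_0}$ coincides near $0$ with the positive definite form $Q=H^*$. Thus $\varphi-Q$ is affine on a ball $B_2\subset V_0$ centered at $u_0$.

\medskip
{\em Step 6.} We find the periodic point. By (ii) and \eqref{sect}, there is $j\geq1$ with $V_j\Subset B_2$. Put $\ell=k_j$ and $A=M_j$. Comparing quadratic parts in \eqref{branch} on $\alpha_j^{-1}(B_2)$ gives $Q\circ A=d^\ell Q$. So $\alpha_j^{-1}$ is a contraction for $Q$, and it maps $\overline{B_2}$ into $B_2$. Its fixed point lies in $B_2\cap\Xi^n$. We move this point to $0$ by rescaling the $t_i$, and we replace $B$ by a small $Q$-ball centered at $0$.
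\end{proof}

\section{Flat uniformization}\label{s5}

In this section we pass from the chart of Theorem \ref{quad} to the whole Julia set, and then we construct the Latt\`es model. We keep the assumption $\dim\mu=n$.

\begin{defn}\label{flat}
A {\em flat uniformization} of $f$ consists of a positive definite quadratic form $Q$ on $\R^n$, a discrete cocompact group $\Gamma$ of $Q$-isometries, a $Q$-similarity $\beta$ of ratio $\sqrt d$, and a continuous map $P:\R^n\to X^{\an}$, such that:
\begin{itemize}
\item[(1)] $P$ induces a homeomorphism $\R^n/\Gamma\to J$, which carries the normalized volume to $\mu$;
\item[(2)] $f\circ P=P\circ\beta$;
\item[(3)] for every nonzero section $s$ of $L^m$, the function $\log\|s\|\circ P+mQ$ is convex and piecewise affine.
\end{itemize}
\end{defn}

Replacing $L$ by a power only rescales $Q$.

\medskip
{\em The Poincar\'e map.} Fix the data of Theorem \ref{quad} and put $F=f^\ell$. From now on, distances refer to $Q$. The formula
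\[
P(u)=F^j(\iota(A^{-j}u)),\qquad u\in A^jB,
\]
defines a continuous map $P:\R^n\to X^{\an}$ with $P|_B=\iota$ and $P\circ A=F\circ P$. By Lemma \ref{factor}, $\mu|_U$ is a positive multiple of Lebesgue measure on $\iota(B)$. In particular $J\cap U=\iota(B)$. By Lemma \ref{open}, $P$ is therefore an {\em open} map from $\R^n$ to $J$.

For a nonzero section $s$ of $L^m$ and $u\in A^jB$, we have
\begin{equation}\label{theta}
\log\|s(Pu)\|=\log\big|(F^j)^*s/s_0^{md^{\ell j}}\big|(\iota A^{-j}u)-md^{\ell j}\varphi(A^{-j}u).
\end{equation}
The first term on the right is convex and piecewise rational affine. The function $d^{\ell j}\varphi(A^{-j}u)-Q(u)$ is affine. This proves (3). It also shows that $\log|h|\circ P$ is piecewise rational affine for every $h\in K(X)^\times$.

We next determine the fibers of $P$. The following lemma is close in spirit to the description of submetries with discrete fibers in \cite{La}.

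\begin{lem}\label{sim}
Let $\epsilon\in\{0,1\}$, and suppose that $P(u')=f^\epsilon(P(u))$. Then there is a rational similarity $\gamma$ of ratio $d^{\epsilon/2}$ such that $\gamma u=u'$ and $P\circ\gamma=f^\epsilon\circ P$ on all of $\R^n$.
\end{lem}

\begin{proof}
Put $P'=f^\epsilon\circ P$ and $\cR=\{(v,v'):P'(v)=P(v')\}$. Both $P$ and $P'$ are continuous open maps to $J$. Hence
\begin{equation}\label{proj}
\text{both projections }\cR\to\R^n\text{ are open.}
\end{equation}
For an affine map $\gamma$, let $C_\gamma$ be the closed set $\{v:P(\gamma v)=P'(v)\}$.

\medskip
{\em Step 1.} Every bounded part of $\cR$ lies in finitely many graphs of rational affine maps. To see this, fix a large $j$. Each $t_i$ satisfies a nontrivial equation $\sum_a(c_a\circ F^j)\,t_i^a=0$ with $c_a\in K(X)$. Let $(v,v')\in\cR$ with $v'\in A^jB$. At the point $\iota(A^{-j}v')$, two nonzero terms of this equation have the same absolute value. So for some $a\neq b$,
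\[
(a-b)\,(A^{-j}v')_i=\log|c_b/c_a|(Pv')=\log|(c_b/c_a)\circ f^\epsilon|(Pv).
\]
The right side is a piecewise rational affine function of $v$, which proves the claim.

\medskip
{\em Step 2.} Call $\gamma$ {\em essential} if $C_\gamma$ has nonempty interior. The graphs in Step 1 may be taken to be essential. Indeed, let $(v,v')\in\cR$. By \eqref{proj}, a neighborhood of $v$ is covered by the sets $C_\gamma$ for those $\gamma$ in the finite list which satisfy $\gamma v=v'$. One of these closed sets has an interior point.

If $\gamma$ is essential, then $\log\|s_0\|\circ P\circ\gamma=\log\|(f^\epsilon)^*s_0\|\circ P$ on an open set. By (3), the function $Q\circ\gamma-d^\epsilon Q$ is piecewise affine there. So $\gamma$ is a similarity of ratio $d^{\epsilon/2}$.

\medskip
{\em Step 3.} It remains to prove that $C_\gamma=\R^n$ for essential $\gamma$. Let $O$ be an open ball meeting the interior of $C_\gamma$. Let $\cG\ni\gamma$ be a finite set of essential maps whose graphs cover $\cR\cap(O\times\gamma O)$. Let $Z$ be the union of the proper affine subspaces $\{\gamma'=\gamma\}$, for $\gamma'\in\cG\setminus\{\gamma\}$. By \eqref{proj}, the nonempty set $C_\gamma\cap(O\setminus Z)$ is open and closed in $O\setminus Z$.

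Suppose that it is not all of $O\setminus Z$. Following a segment in general position, we find a point $w\in O$ with two properties. First, $w$ lies on exactly one of the above subspaces, and this subspace is a hyperplane. Second, near $w$, one open side of the hyperplane is contained in $C_\gamma$ and the other is disjoint from it. Let $r$ be the reflection in the hyperplane. An element of $\cG$ sending $w$ to $\gamma w$ can only be $\gamma$ or $\gamma r$.

Take $v$ close to $w$ on the second side, so that $v\notin C_\gamma$ and $rv\in C_\gamma$. We apply \eqref{proj} at $(w,\gamma w)\in\cR$ twice. The point $v$ is related to a point near $\gamma w$, which must be $\gamma rv$. The point $\gamma v$ is related to a point near $w$, which must be $rv$. Therefore
\[
P(\gamma v)=P'(rv)=P(\gamma rv)=P'(v),
\]
which contradicts $v\notin C_\gamma$. So $O\subset C_\gamma$, and $O$ can be taken arbitrarily large.
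\end{proof}

\begin{prop}\label{unif}
The form $Q$ and the map $P$ are part of a flat uniformization in which $\beta$ and all elements of $\Gamma$ are rational.
\end{prop}

\begin{proof}
Let $\Gamma$ be the group of rational isometries $\gamma$ with $P\circ\gamma=P$. By Lemma \ref{sim}, its orbits are the fibers of $P$. It is discrete because $P$ is injective on $B$. The identity $P\circ A=F\circ P$ gives $A\Gamma A^{-1}\subset\Gamma$.

We show that $\Gamma$ is cocompact. Let $r$ be the radius of $B$, and consider the increasing sequence of sets $Z_j=A^{-j}(\Gamma0)$. By Poincar\'e recurrence, almost every $u\in B$ satisfies $A^ju\in\Gamma B$ for infinitely many $j$. For these $j$ we have $\dist(u,Z_j)\leq rd^{-\ell j/2}$. By compactness, there is $j$ such that $\dist(\cdot,Z_j)\leq r/2$ on $\overline B$. The isometry group $A^{-j}\Gamma A^j$ acts transitively on $Z_j$. So $\dist(\cdot,Z_j)$ takes no value in $(r/2,r]$. As $\R^n$ is connected, $\dist(\cdot,Z_j)\leq r/2$ everywhere, and $\Gamma$ is cocompact.

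Now $P(\R^n)\subset J$ is compact, $F$-invariant and of positive measure. It has full measure by Proposition \ref{mix}, so it equals $J$. Thus $P$ induces a homeomorphism $\R^n/\Gamma\to J$. Since $f(P(0))\in J$, Lemma \ref{sim} with $\epsilon=1$ provides $\beta$.

Let $\lambda$ be the image on $J$ of the normalized volume. For large $j$, every $Z\subset J$ satisfies $Z=F^j(\iota(B\cap A^{-j}P^{-1}Z))$. Hence $\mu\ll\lambda$ by Lemma \ref{open}. By Bieberbach's theorem, the translations in $\Gamma$ form a lattice $\Lambda$ of finite index. The matrix $A$ induces an expanding, hence ergodic, endomorphism of $\R^n/\Lambda$. So $\lambda$ is invariant and ergodic for $F$, and therefore $\mu=\lambda$.
\end{proof}

{\em The Latt\`es model.} The rationality of $\Gamma$ and $\beta$ allows us to lift them to an abelian variety.

\begin{prop}\label{lattes}
There is a totally degenerate Latt\`es map whose Julia set, dynamics and canonical measure are $\R^n/\Gamma$, the map induced by $\beta$, and the normalized volume.
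\end{prop}

\begin{proof}
We have $\Lambda\subset\Xi^n$ and $\beta\Gamma\beta^{-1}\subset\Gamma$. Let $b$ be the symmetric bilinear form with $b(u,u)=2Q(u)$, and put $h=\log\|s_0\|\circ P+Q$. For $\omega\in\Lambda$,
\[
h(u+\omega)-h(u)=b(\omega,u)+Q(\omega).
\]
By \eqref{theta}, the left side has rational slopes. So the linear form $b(\omega,\cdot)$ has rational coefficients.

The linear parts of $\beta$ and of the elements of $\Gamma$ are rational matrices preserving $\Lambda$. The ring they generate is thus a finitely generated $\Z$-module, and it preserves a lattice $N\subset\Q^n$. The group of elements of $K$ of absolute value one is divisible, so $\log|\;|:K^\times\to\Xi$ has a homomorphic section. This section embeds $\Xi^n=N\otimes\Xi$ in the group of $K$-points of the torus $\mathbb T=N\otimes\Gm$. It lifts $\beta$ and $\Gamma$ to affine endomorphisms of $\mathbb T$, compatibly with composition.

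A suitable nonzero integer multiple of $\omega\mapsto b(\omega,\cdot)$ is a homomorphism $\Lambda\to N^\vee$ satisfying the Riemann conditions. Hence $\mathbb T^{\an}/\Lambda$ is the analytification of a polarized, totally degenerate abelian variety $\cA$ \cite[\S2]{BLu}. The finite group $G=\Gamma/\Lambda$ acts on $\cA$ and preserves the polarization. The lift $\widetilde\beta$ multiplies the polarization by $d$ and descends to $\cA/G$.

On $\Pic^0(\cA)_\Q^G$, the operator $\widetilde\beta^*$ is annihilated by the characteristic polynomial of the linear part of $\beta$, whose roots have modulus $\sqrt d$. So $\widetilde\beta^*-d$ is invertible there. The polarization is therefore represented by some $L'\in\Pic(\cA)_\Q^G$ with $\widetilde\beta^*L'=dL'$. A multiple of $L'$ descends and polarizes the induced map of $\cA/G$.

Take a fixed point of $\widetilde\beta$ as origin. The canonical metric for $\widetilde\beta$ is then the usual canonical metric on $L'$. Its normalized measure is the Haar measure of the skeleton $\R^n/\Lambda$ (\cite{Gu}, or \cite[Theorem 4.3]{Liu}). Pushing it forward to $(\cA/G)^{\an}=\cA^{\an}/G$ proves the proposition.
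\end{proof}

\section{A Zdunik theorem}\label{s6}

We can now assemble the main result. The field $K$ is no longer required to have a countable dense subfield.

\medskip
{\em Extension of scalars.} Let $K_0\subset K$ be a closed, algebraically closed, non-trivially valued subfield, and suppose that $(X,L,f)$ comes from $(X_0,L_0,f_0)$ over $K_0$. For $x\in X_0^{\an}$, the tensor product norm on $\cH(x)\widehat\otimes_{K_0}K$ is multiplicative. This defines a continuous section $\sigma:X_0^{\an}\to X^{\an}$ of the projection, compatible with morphisms \cite[\S3]{Po}. It sends monomial norms to monomial norms.

The canonical measure $\mu_0$ of $f_0$ satisfies $\sigma_*\mu_0=\mu$. Indeed, the corresponding identity holds for model metrics, since the components of a reduced special fiber stay reduced and irreducible under the extension. It passes to the limit because $\sigma$ is continuous. So $\sigma$ identifies the two Julia sets, together with their dynamics and measures.

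\begin{theo}[\textbf{Non-archimedean Zdunik theorem}]\label{main}
Let $K$ be an algebraically closed, complete, non-trivially valued non-archimedean field. Let $f$ be a polarized endomorphism of a normal projective variety of dimension $n\geq1$ over $K$. The following conditions are equivalent.
\begin{itemize}
\item[(a)] $\dim\mu=n$.
\item[(b)] Some $\nu_t$ is not singular with respect to Lebesgue measure.
\item[(c)] $f$ has a flat uniformization.
\end{itemize}
When they hold, there is a homeomorphism from $J$ onto the Julia set of a totally degenerate Latt\`es map over $K$ which conjugates the two maps and identifies their canonical measures.
\end{theo}

\begin{proof}
Clearly (b) implies (a).

Assume (a). Choose a sequence of tuples $t$ with $\dim\nu_t\to n$. These tuples and $(X,L,f)$ are defined over a field $K_0$ as above which has a countable dense subfield. The measures $\nu_t$ are the same over $K_0$, so $\dim\mu_0=n$. Propositions \ref{unif} and \ref{lattes} give a flat uniformization $P_0$ and a Latt\`es model over $K_0$. The map $P=\sigma\circ P_0$ satisfies (1) and (2) of Definition \ref{flat}. It also satisfies (3), because \eqref{theta} holds in the chart obtained by extension of scalars. This proves (c). Extending the Latt\`es model to $K$ proves the last assertion.

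Assume (c). By (3), the points of $J$ lie over the generic point of $X$, and $\log|h|\circ P$ is piecewise affine for every $h\in K(X)^\times$. Choose $t_1,\dots,t_r\in K(X)^\times$, with $r$ maximal, such that the functions $\log|t_i|\circ P$ are affine with independent gradients on some ball $O$ on which $P$ is injective. By maximality, every $\log|h|\circ P$ is constant on the fibers of $(\log|t_i|\circ P)_i$ in $O$. The functions $\log|h|$ separate the points of $J$, so $r=n$. Then $\nu_t$ dominates a positive multiple of Lebesgue measure on an open set, which is (b).
\end{proof}

\begin{cor}
If $\dim\mu=n$, then $d^n$ is a perfect square and the topological entropy of $f|_J$ is $\frac n2\log d$. In particular, $\dim\mu<n$ whenever $n$ is odd and $d$ is not a square.
\end{cor}

\begin{proof}
The similarity $\beta$ induces an expanding covering of $\R^n/\Lambda$ of degree $d^{n/2}$. The map $f|_J$ is a factor of this covering with at most $[\Gamma:\Lambda]$ points in each fiber.
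\end{proof}

\begin{rem}
For $X=\PP^1$, the orbifold $\R/\Gamma$ embeds in a tree, so it is a segment. The implication (b)$\Rightarrow$(c) then gives the second assertion of \cite[Th\'eor\`eme A]{FR}. The first assertion of that theorem also describes singular measures which charge a segment. We do not treat its analogue for $n\geq2$, that is, the structure of $J$ when $\mu$ charges a skeleton and $\dim\mu<n$.
\end{rem}

\end{document}
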